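\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{\bf Nontangential limits of positive solutions of critical and supercritical semilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\it 2020 Mathematics Subject Classification:} 35J61, 31B25, 35B33, 35B45.\smallskip

\noindent{\it Keywords:} Fatou theorem, boundary trace, Lane-Emden equation, a priori estimates, heat flow, bubbles.

\begin{abstract}
We consider nonnegative solutions of (E) $-\Delta u=f(u)$ in a bounded Lipschitz domain of $\R^N$, $N\ge3$, with no condition on the boundary. We prove that Fatou's theorem on nontangential convergence holds for (E) if $f\ge 0$ has polynomial growth and satisfies the Ambrosetti-Rabinowitz condition with a constant $\theta>6$. The value $6$ is optimal in every dimension. For $f(u)=u^{\frac{N+2}{N-2}}$ we construct, in any bounded smooth domain, a positive solution which has zero boundary trace and is nontangentially unbounded at every boundary point. In particular, when $N=3$ and $f(u)=u^p$ with $p>1$, Fatou's theorem holds if and only if $p\neq5$.
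\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the pointwise boundary values of nonnegative solutions of
\begin{equation}\label{E}
-\Delta u=f(u)\qquad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain, $N\ge3$, and $f$ is continuous and nonnegative on $[0,\infty)$. The model is the Lane-Emden equation
\begin{equation}\label{LE}
-\Delta u=u^p\qquad\text{in }\Omega,\qquad p>1.
\end{equation}
Solutions belong to $C^2(\Omega)$, and nothing is assumed about their size or their energy near $\partial\Omega$. We put $\rho(x)=\operatorname{dist}(x,\partial\Omega)$ and
$$\Gamma_a(z)=\{x\in\Omega:|x-z|<(1+a)\rho(x)\}\qquad\text{for }z\in\partial\Omega,\ a>0.$$
A function has the {\it nontangential limit} $l$ at $z$ if it tends to $l$ along every sequence which converges to $z$ within some $\Gamma_a(z)$.

A nonnegative solution is superharmonic. Hence, if $\Omega$ is smooth, $u=\mathbb G_\Omega[f(u)]+\mathbb P_\Omega[\nu]$, where $\mathbb G_\Omega$ and $\mathbb P_\Omega$ are the Green and Poisson operators and the measure $\nu$ is the {\it boundary trace} of $u$. By Fatou's theorem the second term has a finite nontangential limit almost everywhere. Green potentials behave differently: they tend to zero along almost every normal, a result which goes back to Littlewood \cite{Li}, but they need not have nontangential limits (see \cite{To}). The problem is to decide when the equation restores Fatou's theorem.

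Hirata \cite{Hi1}, \cite{Hi2} studied the inequalities $0\le-\Delta u\le c\rho^{-\alpha}u^p$ and proved a Fatou theorem for them, under conditions which keep $p$ at or below $\frac N{N-2}$. For equation \eqref{LE}, the whole range $p<\frac{N+2}{N-2}$ is a consequence of the universal estimate of Pol\'a\v cik, Quittner and Souplet \cite{PQS}, which rests on the Liouville theorem of Gidas and Spruck \cite{GS}. Measure boundary data and isolated boundary singularities are treated in \cite{BVVi} and \cite{BVPV}, and solutions with prescribed boundary singularities are constructed in \cite{DMP} and \cite{SoZo}. For $p\ge\frac{N+2}{N-2}$ the universal estimate is false, and as far as we know the validity of Fatou's theorem has not been decided for any of these exponents.\smallskip

We first show that a strongly supercritical source restores the theorem. With $F(s)=\int_0^sf$, our assumption is that for some $c_0>0$, $q\ge1$ and $\theta>6$,
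\begin{equation}\label{H}
0\le f(s)\le c_0(1+s)^q\quad\text{and}\quad\theta F(s)\le sf(s)+c_0\qquad\text{for all }s\ge0.
\end{equation}
The exponent $q$ is arbitrary, and $f$ need not be monotone or asymptotic to a power. The function $s^p$ satisfies \eqref{H} if and only if $p>5$.

\begin{thm}\label{T1}
Let $\Omega$ be a bounded Lipschitz domain and let $f$ satisfy \eqref{H}. Then every nonnegative solution $u$ of \eqref{E} has a finite nontangential limit at almost every point of $\partial\Omega$, for the surface measure. Almost everywhere this limit equals that of the greatest harmonic minorant of $u$.
\end{thm}

The proof relies on the following local estimate, in which the value of a solution at a single point controls its maximum.

\begin{thm}\label{T2}
Let $f$ satisfy \eqref{H}. There exist $\eps_0,c>0$, depending only on $N$, $q$ and $\theta$, with the following property. If $u\ge0$ solves $-\Delta u=f(u)$ in $B_{7r}(x_0)$ and $A=1+\inf_{B_r(x_0)}u$ satisfies $c_0r^2A^{q-1}\le\eps_0$, then
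$$u\le cA\qquad\text{in }B_r(x_0).$$
\end{thm}

The classical $\eps$-regularity theorem for supercritical powers, due to Pacard \cite{Pa}, starts from the smallness of the energy and uses a monotonicity formula which comes from scale invariance. Here the energy is not known to be bounded and the equation has no scale invariance. We use instead the stress tensor of $u$, which is divergence free. When $\theta>6$ its averages have rank at least $N-2$, up to lower order terms, and this prevents the energy from concentrating on sets of dimension less than $N-2$. The relation between rank and dimension for divergence free measures is established in \cite{ADHR}. The idea of obtaining such dimension bounds from a monotone quantity along the heat flow is that of Stolyarov \cite{St}. We need a quantitative version which tolerates the lower order terms, and we prove it in Section 2.\smallskip

At the Sobolev exponent the conclusion of Theorem \ref{T1} may fail at all points.

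\begin{thm}\label{T3}
Let $\Omega$ be a bounded smooth domain and $p=\frac{N+2}{N-2}$. There exists a positive solution $u\in C^\infty(\Omega)$ of \eqref{LE} with the following properties.\smallskip

\noindent 1- The boundary trace of $u$ is zero, that is $u=\mathbb G_\Omega[u^p]$.\smallskip

\noindent 2- For some $a>0$ and every $z\in\partial\Omega$,
\begin{equation}\label{unb}
\limsup_{\Gamma_a(z)\ni x\to z}u(x)=\infty.
\end{equation}
3- For almost every $z\in\partial\Omega$, \eqref{unb} holds for all $a>0$.
\end{thm}

This solution contains infinitely many layers of bubbles, each layer being spread along the whole boundary. The construction belongs to the gluing methods of Schoen \cite{Sc} and Mazzeo and Pacard \cite{MP}, and it proceeds by successive additions as in \cite{DMP}. The main point is that the number of bubbles in a layer is unbounded, while the ratio of their spacing to their depth must be the same for all layers.

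We say that {\it Fatou's theorem holds for $(N,p)$} if, in every bounded smooth domain of $\R^N$, every positive solution of \eqref{LE} has a finite nontangential limit almost everywhere.

\begin{cor}\label{C}
Let $N\ge3$ and $p>1$.\smallskip

\noindent 1- Fatou's theorem holds for $(N,p)$ if $p<\frac{N+2}{N-2}$ or $p>5$.\smallskip

\noindent 2- It fails if $p=\frac{n+2}{n-2}$ for some integer $n$ with $3\le n\le N$.\smallskip

\noindent In particular, when $N=3$ it holds if and only if $p\ne5$.
\end{cor}

Thus both bounds in assertion 1 are sharp, and in no dimension can $\theta=6$ be allowed in Theorem \ref{T1}. When $N\ge4$, the exponents between $\frac{N+2}{N-2}$ and $5$ which are not listed in assertion 2 are not decided here.

\section{A priori estimates}

\subsection{The energy estimate}

Throughout this section $C$, $c$ and $\gamma$ are positive constants which depend only on $N,q,\theta$ and may change from line to line. Let $\mathcal G$ be the set of continuous functions $g$ on $[0,\infty)$ such that, with $G(s)=\int_0^sg$,
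$$0\le g(s)\le(1+s)^q,\qquad\theta G(s)\le sg(s)+1.$$
If $g\in\mathcal G$, then $\eta g\in\mathcal G$ for $0<\eta\le1$, and $A^{-q}g(A\,\cdot)\in\mathcal G$ for $A\ge1$.

\begin{prop}\label{P1}
Let $g\in\mathcal G$ and let $v\ge0$ solve $-\Delta v=g(v)$ in $B_4$. If $\int_{B_4}v\le1$, then $\int_{B_1}vg(v)\le C$.
\end{prop}

This will follow by iteration from a sublinear inequality.

\begin{lem}\label{L1}
Let $g\in\mathcal G$, let $v\ge0$ solve $-\Delta v=g(v)$ in $B_4$, and let $H\ge1$ satisfy
$$\int_{B_4}v\le H^{1/8},\qquad\int_{B_3}|\nabla v|^2\le H.$$
Then $\int_{B_1}vg(v)\le CH^{1-\gamma}$.
\end{lem}

We keep the assumptions of this lemma until it is proved, and we fix
\begin{equation}\label{par}
\gamma_0=\frac1{8N},\qquad\eps=\frac1{288N^2(q+1)},\qquad\delta=\frac{\theta-6}{48\,\theta}.
\end{equation}
Testing the equation with a cut-off function, then using Sobolev's inequality and interpolation between $L^1$ and $L^{2^*}$, $2^*=\frac{2N}{N-2}$, we get
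\begin{equation}\label{pre}
\int_{B_3}g(v)\le CH^{1/8},\qquad\|v\|_{L^{2^*}(B_3)}^2\le CH,\qquad\int_{B_3}v^2\le CH^{1-\gamma_0}.
\end{equation}
For $\zeta\in C_c^\infty(B_4)$ there holds
\begin{equation}\label{id}
\int\zeta^2|\nabla v|^2=\int\zeta^2vg(v)+\frac12\int v^2\Delta(\zeta^2).
\end{equation}
Hence $\int_{B_2}vg(v)\le CH$, and we may assume that $H$ is large.

\subsection{The heat extension of the stress tensor}

Fix $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ in $B_1$. We set $w=\psi v$ and
$$\mu=\psi^2|\nabla v|^2+\psi^2vg(v)+(1+v^2)\one_{B_2},\qquad
T=\big(\tfrac12|\nabla v|^2-G(v)\big)I-\nabla v\otimes\nabla v.$$
Then $\dv T=0$, $\int\mu\le CH$ and $w^2+|\nabla w|^2+\psi^2|T|\le C\mu$. Let $P_t=e^{t\Delta}$. On $\R^N\times(0,1]$ we define
$$m=P_t\mu,\qquad\ell=\nabla\log m,\qquad S=\frac{P_t(\psi^2T)}m,\qquad X=\frac{P_t(2\psi T\nabla\psi)}m.$$
The matrix $S$ is symmetric and $|S|\le C$. From $\dv(mS)=mX$ and the Cauchy-Schwarz inequality,
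\begin{equation}\label{div}
S\ell=X-\dv S,\qquad\int m|X|^2\le C\int|\nabla\psi|^2|T|\le CH.
\end{equation}
We denote by $E_t$ the set of points where $S(\cdot,t)$ has at least three eigenvalues in $(-\delta,\delta)$, counted with multiplicity.

We compare $m$ with the threshold $\Lambda(t)=H^{9/8}t^{-1-\eps}$. For $\sigma\in(0,1)$ put
$$b=\frac\sigma tP_t(w^2),\qquad\omega=\frac m{m+b},\qquad Z=\log\frac{m+b}\Lambda,\qquad h=m\beta'(Z),$$
where $\beta(s)=(1+e^{-\sigma s})^{-1}$. Notice that
\begin{equation}\label{beta}
0<\beta'\le\sigma\beta,\qquad|\beta''|\le\sigma\beta',\qquad\beta(s)\le e^{\sigma s},\qquad\beta'(s)\le e^{-\sigma|s|}.
\end{equation}

\begin{lem}\label{L2}
There exist $\sigma,\kappa\in(0,1)$, depending only on $N,q,\theta$, such that $\kappa|S|^2\le\frac12$ and $J(t)=\int m\beta(Z)(1-\kappa|S|^2)$ satisfies
\begin{equation}\label{mono}
J'(t)\ge\frac\eps{2t}\int h-C\mathcal R(t),\qquad\text{where }\ \mathcal R(t)=H+\frac1t\int_{E_t}h\omega.
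\end{equation}
\end{lem}

\pf{Proof} In this proof $C$ does not depend on $\sigma$ or $\kappa$. Locally in $t>0$, $m$ has Gaussian decay and the derivatives of $\log m$, $S$ and $Z$ grow at most polynomially. This justifies the integrations by parts. We write
$$\mathcal A=\frac1t\int h,\quad\mathcal A_1=\frac1t\int h\omega,\quad\mathcal I=\int h\omega(2-\omega)|\ell|^2,\quad\mathcal D=\int m\beta(Z)|\nabla S|^2.$$
Then $\mathcal A_1\le\mathcal A$, $\int h\omega|\ell|^2\le\mathcal I$ and $\int h|\nabla S|^2\le\sigma\mathcal D$. We have $\nabla Z=\omega\ell+Y$ with $Y=\nabla b/(m+b)$. Since
$$|\nabla b|^2\le4\sigma^2t^{-2}P_t(w^2)P_t(|\nabla w|^2)\le C\sigma t^{-1}bm,$$
we get $|Y|^2\le C\sigma\omega/t$. Therefore
\begin{equation}\label{Y}
\sigma^{-1/2}|\ell||Y|+\omega|\ell||\nabla Z|+|\nabla Z|^2\le C\big(\omega|\ell|^2+t^{-1}\big).
\end{equation}

\noindent{\it Step 1: the derivative of $J$.} Let $\mathcal L=\partial_t-\Delta-2\ell\cdot\nabla$, so that $(\partial_t-\Delta)(m\varphi)=m\mathcal L\varphi$. Then $\mathcal LS=0$, and $k=1-\kappa|S|^2$ satisfies $\mathcal Lk=2\kappa|\nabla S|^2$. Because $(\partial_t-\Delta)(m+b)=-b/t$,
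$$\mathcal LZ=\frac{\eps+\omega}t+|\nabla Z|^2-2\ell\cdot\nabla Z
=\frac{\eps+\omega}t-\omega(2-\omega)|\ell|^2-2(1-\omega)\ell\cdot Y+|Y|^2.$$
Moreover
$$J'=\int m\Big(k\beta'\mathcal LZ-k\beta''|\nabla Z|^2+2\kappa\beta|\nabla S|^2-2\beta'\nabla Z\cdot\nabla k\Big).$$
We use $|k-1|\le C\kappa$, $|\nabla Z\cdot\nabla k|\le C\kappa(|\nabla Z|^2+|\nabla S|^2)$, \eqref{beta} and \eqref{Y}, and obtain
\begin{equation}\label{J1}
J'\ge\eps\mathcal A+\mathcal A_1-\mathcal I+(2\kappa-C\sigma)\mathcal D-C(\kappa+\sqrt\sigma)(\mathcal A+\mathcal I).
\end{equation}

\noindent{\it Step 2: estimate of $\mathcal I$.} Take $\chi\in C_c^\infty(-\delta,\delta)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and let $\Pi$ be the matrix $\chi(S)$. Then $0\le\Pi\le I$, $|\nabla\Pi|\le C|\nabla S|$, $I-\Pi\le CS^2$, and $\operatorname{tr}\Pi\le2$ outside $E_t$. By \eqref{div},
\begin{equation}\label{I1}
\int h\omega(2-\omega)\,(I-\Pi)\ell\cdot\ell\le C\int h|S\ell|^2\le CH+C\sigma\mathcal D.
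\end{equation}
Next, $h\omega=m^2(m+b)^{-1}\beta'(Z)$, whence
$$\nabla(h\omega)=h\omega\Big((2-\omega)\ell-Y+\frac{\beta''}{\beta'}\nabla Z\Big).$$
Since $\dv(h\omega\,\Pi\ell)$ has integral zero,
$$\int h\omega(2-\omega)\,\Pi\ell\cdot\ell=\int h\omega\Big(-\Pi:D^2\log m-\dv\Pi\cdot\ell+\Pi\ell\cdot\big(Y-\tfrac{\beta''}{\beta'}\nabla Z\big)\Big).$$
The function $e^{|x|^2/4t}m$ is log-convex in $x$, so $D^2\log m\ge-\frac1{2t}I$ (this is the Euclidean case of Hamilton's inequality \cite{Ha}). The first term on the right is therefore at most $\mathcal A_1+\frac N{2t}\int_{E_t}h\omega$. The second is at most $C(\sigma\mathcal D\mathcal I)^{1/2}$. By \eqref{Y} the third is at most $C\sqrt\sigma(\mathcal A+\mathcal I)$. We add \eqref{I1} and absorb $C\sqrt\sigma\,\mathcal I$. For $\sigma$ small this gives
$$\mathcal I\le\mathcal A_1+C\sqrt\sigma(\mathcal A+\mathcal D)+C\mathcal R.$$
Inserting this in \eqref{J1},
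$$J'\ge(\eps-C\kappa-C\sqrt\sigma)\mathcal A+(2\kappa-C\sqrt\sigma)\mathcal D-C\mathcal R.$$
It remains to choose first $\kappa$, then $\sigma$, small enough.\qed

From now on $\sigma$ and $\kappa$ are fixed. The condition $\theta>6$ enters in the next lemma.

\begin{lem}\label{L3}
For $0<t\le1$ there holds $\int_{E_t}h\omega\le CH^{1-\gamma}t^\gamma$.
\end{lem}

\pf{Proof} Put $M=H^{3/4}t^{-\eps}$ and
$$E_t'=E_t\cap\{P_t(w^2)\le e^{-N/\delta}M^2\},\qquad\lambda=(1+v^2)\one_{B_2}+\psi^2vg(v)\one_{\{w\le M/\delta\}}.$$
On $E_t\setminus E_t'$ we have $e^Z\ge b/\Lambda\ge cH^{3/8}t^{-\eps}$. By \eqref{beta}, the integral of $h\omega$ over this set is at most $CH(H^{-3/8}t^\eps)^\sigma$.\smallskip

\noindent{\it Step 1: we claim that $m\le CP_t\lambda$ on $E_t'$.} Fix $x\in E_t'$ and write $m=m_1+m_2+m_3$ at $(x,t)$, according to the three terms of $\mu$. If $e_1,e_2,e_3$ are orthonormal, then $\sum_iTe_i\cdot e_i\ge\frac12|\nabla v|^2-3G(v)$. We take for $e_i$ eigenvectors of $S(x,t)$ with eigenvalues in $(-\delta,\delta)$, multiply by $\psi^2$ and apply $P_t$. This yields
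\begin{equation}\label{m1}
m_1\le\frac6\theta m_2+m_3+6\delta m.
\end{equation}

For an inequality in the other direction, let $w_M=(w-M)_+$. For the Gaussian probability measure $\varphi\mapsto P_t\varphi(x)$, the set $\{w_M>0\}$ has measure at most $e^{-N/\delta}$. By Jensen's inequality the entropy of $w_M^2$ is at least $\frac N\delta P_t(w_M^2)$. By the logarithmic Sobolev inequality \cite{Gr} it is at most $4tP_t(|\nabla w_M|^2)$. Since $\Delta P_t\varphi\ge-\frac N{2t}P_t\varphi$ for $\varphi\ge0$, we deduce
\begin{align*}
P_t(-w_M\Delta w)&=P_t(|\nabla w_M|^2)-\tfrac12\Delta P_t(w_M^2)\\
&\le(1+\delta)P_t(|\nabla w|^2)\le(1+3\delta)m_1+Cm_3.
\end{align*}
On the other hand $w_M\le\psi v$, so that
$$-w_M\Delta w\ge w_M\psi g(v)-\delta\psi^2|\nabla v|^2-Cv^2\one_{B_2},$$
and $w_M\ge(1-\delta)\psi v$ where $w>M/\delta$. Thus $(1-\delta)m_2\le(1+4\delta)m_1+CP_t\lambda$, and
\begin{equation}\label{m2}
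m_2\le m_1+4\delta m+CP_t\lambda.
\end{equation}
By \eqref{m1} and \eqref{m2}, $(1-\frac6\theta)m_1\le10\delta m+CP_t\lambda$. Consequently
$$m\le2m_1+4\delta m+CP_t\lambda\le\frac{24\,\theta\delta}{\theta-6}\,m+CP_t\lambda=\frac m2+CP_t\lambda,$$
which is the claim.\smallskip

\noindent{\it Step 2: end of the proof.} Let $K=t^{-1/(2q+2)}$ and $\lambda'=\lambda\one_{\{v>K\}}$. Then $\lambda-\lambda'\le CK^{q+1}=Ct^{-1/2}$. At each point of $E_t'$ we thus have $m\le Ct^{-1/2}$ or $m\le CP_t\lambda'$. In the first case
$$h\omega\le m(\omega e^Z)^\sigma=m(m/\Lambda)^\sigma\le Cm\,(t^{1/2}/H)^\sigma,$$
which has an integral of the required size. In the second case $h\omega\le CP_t\lambda'$, and we must estimate $\int\lambda'$. We have $\psi^2vg(v)\le wg(v)$ everywhere, and $\psi^2vg(v)\le K^{-1}w^2g(v)$ where $v>K$. Hence \eqref{pre} gives the two bounds
$$\int\lambda'\le CH^{1-\gamma_0}+CMH^{1/8}\le CH^{1-\gamma_0}t^{-\eps},$$
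$$\int\lambda'\le CH^{\frac N{N-2}}K^{-\frac4{N-2}}+CM^2H^{1/8}K^{-1}\le CH^3t^{\frac1{2N(q+1)}-2\eps}.$$
We take their geometric mean, with weight $\gamma_0/6$ on the second one. By \eqref{par} the result is $\int\lambda'\le CH^{1-\gamma_0/2}t^\eps$.\qed

\subsection{Proof of the energy estimate}

\pf{Proof of Lemma \ref{L1}} Let $t_1=H^{-\gamma_0}$. For $t_1/4\le t\le1$ we have
\begin{equation}\label{start}
e^Z\le CH^{-1/8}t^{-N/2}\le CH^{-1/16}<1,
\end{equation}
since $H$ is large. In particular $J(t_1)\le CH^{1-\gamma}$. As $J\ge0$, Lemmas \ref{L2} and \ref{L3} imply
\begin{equation}\label{cross}
\int_0^{t_1}\!\!\int_{\R^N}h\,dx\,\frac{dt}t\le CH^{1-\gamma}.
\end{equation}
Let $O$ be the set of $x$ such that $Z(x,t)\ge0$ for some $t\in(0,1]$.\smallskip

\noindent{\it Step 1: the energy in $O$.} For $x\in O$ let $s$ be the largest such $t$. By \eqref{start}, $4s<t_1$, $Z(x,s)=0$ and $Z(x,4s)<0$. If $|y-x|\le\sqrt s$ and $2s\le t\le3s$, comparison of the heat kernels gives
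$$c\,(m+b)(x,s)\le(m+b)(y,t)\le C(m+b)(x,4s).$$
Hence $|Z(y,t)|\le C$ for these $(y,t)$, and $\int_0^{t_1}P_t[\beta'(Z(\cdot,t))](x)\frac{dt}t\ge c$. We multiply by $\mu(x)$ and integrate over $O$. By the symmetry of $P_t$ and \eqref{cross},
\begin{equation}\label{O}
\int_O\mu\le CH^{1-\gamma}.
\end{equation}

\noindent{\it Step 2: the energy outside $O$.} Let $B$ be any ball of radius $r\le\frac12$. If there is a point $x\in B\setminus O$, then $\int_B\mu\le Cr^Nm(x,r^2)\le Cr^N\Lambda(r^2)$. In all cases
$$\int_{B\setminus O}\mu\le CH^{9/8}r^{N-2-2\eps}.$$
Let $V=g(v)/v$ on $\{x\in B_1\setminus O:v>H^{3/4}\}$, and $V=0$ elsewhere. Then $V\le v^{-2}\mu$ on this set, and $V\le C/r$ where $v\le r^{-1/q}$. Therefore
$$\int_BV\le CH^{-3/8}r^{N-2-2\eps}\quad\text{and}\quad\int_BV\le CH^{9/8}r^{N-2-2\eps+1/q}.$$
The geometric mean with weights $\frac78$ and $\frac18$ gives $\int_BV\le CH^{-3/16}r^{N-2+\eps}$. Summing over dyadic radii, the Newtonian potential of $V$ is bounded by $CH^{-3/16}$. By Schur's test,
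$$\int Vw^2\le CH^{-3/16}\int|\nabla w|^2\le CH^{13/16}.$$
Finally, the integral of $vg(v)$ over $B_1\cap\{v\le H^{3/4}\}$ is at most $CH^{7/8}$ by \eqref{pre}. Together with \eqref{O} this proves the lemma.\qed

\pf{Proof of Proposition \ref{P1}} Let $e(s)=1+\int_{B_s}|\nabla v|^2$, $2\le s<s'\le3$ and $r=(s'-s)/5$. For $x\in B_{s+r}$ we apply Lemma \ref{L1} to $v(x+r\,\cdot)$, with the nonlinearity $r^2g$ and $H=r^{-8N}e(s')$. A covering argument gives $\int_{B_{s+r}}vg(v)\le Cr^{-C}e(s')^{1-\gamma}$. By interpolation we also have $\int_{B_{s'}}v^2\le Ce(s')^{N/(N+2)}$. Then \eqref{id} and Young's inequality yield
$$e(s)\le\tfrac12e(s')+C(s'-s)^{-C}.$$
Since $e(3)<\infty$, the usual iteration \cite[Lemma 6.1]{Gi} gives $e(2)\le C$. We conclude by using \eqref{id} once more.\qed

\subsection{Proof of Theorem \ref{T2}}

The function $v=A^{-1}u(x_0+r\,\cdot)$ solves $-\Delta v=\eta g(v)$ in $B_7$, with $\eta=c_0r^2A^{q-1}\le\eps_0$ and $g=c_0^{-1}A^{-q}f(A\,\cdot)\in\mathcal G$. Moreover $\inf_{B_1}v\le1$. By the mean value inequality, any nonnegative superharmonic function $\varphi$ in $B_6$ satisfies
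\begin{equation}\label{mv}
\int_{B_4}\varphi\le|B_5|\inf_{B_1}\varphi.
\end{equation}
Fix $x\in B_1$. For $0<s\le1$ let $\bar v(s)$ be the mean of $v$ on $\partial B_s(x)$, and put $y(s)=1+|B_5|\bar v(s)$. As $\bar v(1)$ is at most the mean of $v$ in $B_1(x)$, \eqref{mv} gives $y(1)\le C_1=C_1(N)$.

By \eqref{mv} again, $\tilde v=v(x+s\,\cdot)/y(s)$ has integral at most $1$ over $B_4$. It solves $-\Delta\tilde v=\tau\tilde g(\tilde v)$ with $\tilde g\in\mathcal G$ and $\tau=\eta s^2y(s)^{q-1}$. If $\tau\le1$, Proposition \ref{P1} applies to $\tau\tilde g$. Splitting at the level $K=\tau^{-1/(q+1)}$, we find
$$\int_{B_1}\tau\tilde g(\tilde v)\le C\tau K^q+CK^{-1}\le C\tau^{\frac1{q+1}}.$$
By the divergence theorem this implies
$$-s\,\frac{y'(s)}{y(s)}\le C\big(\eta s^2y(s)^{q-1}\big)^{\frac1{q+1}}.$$
Suppose $y\le2C_1$ on an interval $[s,1]$. If $\eps_0$ is small, then $\tau\le1$ on this interval, and integration gives $y(s)\le\frac32C_1$. By continuity $y\le2C_1$ on $(0,1]$. Letting $s\to0$ we obtain $v(x)\le2C_1/|B_5|$.\qed

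\noindent{\it Remark.} For $f(s)=s^p$ with $p>5$ and $u>0$, one may take $A=\inf_{B_r(x_0)}u$ in this proof. Hence the Harnack inequality $\sup_{B_r(x_0)}u\le c\inf_{B_r(x_0)}u$ holds as soon as $r^2A^{p-1}\le\eps_0$.

\section{Nontangential limits}

We use two classical facts about a bounded Lipschitz domain, whose Martin boundary is $\partial\Omega$ by \cite{HW}.\smallskip

\noindent(i) A nonnegative superharmonic function has a finite minimal fine limit at almost every boundary point, equal to that of its greatest harmonic minorant. This is the Fatou-Na\"im-Doob theorem \cite[Section 9.4]{ArGa}. Harmonic measure and surface measure have the same null sets \cite{Da}.\smallskip

\noindent(ii) If $x_k\to z$ in some $\Gamma_a(z)$ and $0<\eta<1$, then $\bigcup_kB_{\eta\rho(x_k)}(x_k)$ is not minimally thin at $z$ \cite[Section 5]{HW}.

\pf{Proof of Theorem \ref{T1}} Let $z$ be a point where $u$ has a finite minimal fine limit $l$. Let $x_k\to z$ in $\Gamma_a(z)$, put $r_k=\rho(x_k)/7$, and fix $0<\eta<\frac1{14}$. For each $s>0$ the set $\{|u-l|\ge s\}$ is minimally thin at $z$. By (ii), applied to subsequences, it contains only finitely many of the balls $B_{\eta\rho(x_k)}(x_k)$. Hence there are points $x_k'\in B_{\eta\rho(x_k)}(x_k)$ with $u(x_k')\to l$.

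Since $r_k\to0$, Theorem \ref{T2} applies for large $k$ and gives
\begin{equation}\label{wh}
u\le c\,(2+l)\qquad\text{in }B_{r_k}(x_k).
\end{equation}
Then $f(u)$ is also bounded in these balls. Thus $|\nabla u|\le C/r_k$ in $B_{r_k/2}(x_k)$, with $C$ independent of $k$ and $\eta$. It follows that $\limsup_k|u(x_k)-l|\le C\eta$. As $\eta$ is arbitrary, $u(x_k)\to l$. The same argument with $f=0$ applies to the greatest harmonic minorant, and (i) completes the proof.\qed

\section{The critical equation}

In this section $\Omega$ is a bounded smooth domain and, until the proof of Corollary \ref{C}, $p=\frac{N+2}{N-2}$. A solution of \eqref{LE} is called {\it admissible} if it is continuous and positive on $\overline\Omega$.

Given $L\ge10$ and a small $d>0$, let $\{z_j\}$ be a maximal subset of $\partial\Omega$ with mutual distances at least $Ld$. Let $\mathbf n_j$ be the inward unit normal at $z_j$, and put
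$$x_j=z_j+d\,\mathbf n_j,\qquad B^j=B_{d/2}(x_j),\qquad\Omega_0=\Omega\setminus\textstyle\bigcup_jB^j.$$
The next result adds one layer of bubbles to a given solution.

\begin{prop}\label{P2}
There exist $L\ge10$ and $c_1>0$, depending only on $\Omega$, with the following property. If $u$ is admissible, then for all small $d$ there is an admissible solution $u_d$ such that
\begin{equation}\label{mass}
\sum_j\int_{B^j}u_d^p\,\rho\,dx\ge c_1\int_{\partial\Omega}u\,dS.
\end{equation}
Furthermore, when $d\to0$, $u_d\to u$ locally uniformly in $\Omega$ and $\min_ju_d(x_j)\to\infty$.
\end{prop}

In its proof, $C_\Omega$ denotes constants depending only on $\Omega$. The constants $C$ may depend also on $u$ and $L$, but not on $d$ or $j$.

\subsection{The approximate solution}

We begin with the harmonic functions which balance the bubbles. Put $\Phi(y)=|y|^{2-N}$ and $\mathcal J\varphi=(\varphi(0),\nabla\varphi(0))\in\R^{N+1}$. For $R\ge8$ let
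$$D=\R^N\setminus\big(B_1(-3e_N)\cup B_{R/2}(-Re_N)\big).$$

\begin{lem}\label{L4}
There exist $K>0$, $R\ge8$ and functions $\phi,\phi_0,\dots,\phi_N$, harmonic outside $\{-3e_N,-Re_N\}$ and depending only on $N$, such that the following holds with $\Psi=K\Phi+\phi$.\smallskip

\noindent 1- $\mathcal J\phi_0,\dots,\mathcal J\phi_N$ is the canonical basis of $\R^{N+1}$, and $\mathcal J(1+\phi)=0$.\smallskip

\noindent 2- The functions $(1+|y|)^N\phi_i$ and $|y|^N\Psi$ are bounded in $D\setminus\{0\}$.\smallskip

\noindent 3- $\Psi\ge-\frac12$ in $D\setminus\{0\}$.
\end{lem}

\pf{Proof} The vectors $\mathcal J[\partial^\alpha\Phi(\cdot+3e_N)]$, $|\alpha|\ge2$, span $\R^{N+1}$. Indeed, if $(\xi_0,\xi)$ is orthogonal to all of them, the analytic function $\xi_0\Phi+\xi\cdot\nabla\Phi$ is affine, which forces $(\xi_0,\xi)=0$. We take for $\phi_i$ suitable finite combinations of these derivatives.

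Choose $K$ such that $2\sum_i|\phi_i|\le K\Phi$ outside $B_1(-3e_N)$, and let
$$\tilde\phi(y)=-K\big(\Phi(y+Re_N)-R\,\partial_N\Phi(y+Re_N)\big).$$
By Taylor's formula $K\Phi+\tilde\phi=O(|y|^{-N})$ at infinity. In $D$ we have $|\tilde\phi|+|\nabla\tilde\phi|\le C(N)KR^{2-N}$, which is at most $\frac12$ for large $R$. The components $\xi_i$ of $\mathcal J(1+\tilde\phi)$ then satisfy $|\xi_i|\le2$, and $\phi=\tilde\phi-\sum_i\xi_i\phi_i$ has the required properties.\qed

Let $y_j(x)=\mathcal O_j(x-x_j)/d$, where $\mathcal O_j$ is a rotation with $\mathcal O_j\mathbf n_j=e_N$. We denote by $\mathcal J_j$ the operator $\mathcal J$ in the variable $y_j$. The complement of $D$ is a bounded subset of $\{y\cdot e_N\le-2\}$. By the uniform exterior ball condition, $y_j(\overline\Omega)\subset D$ for small $d$.

Set $a_j=u(x_j)$. A ball of radius $s\ge Ld$ contains at most $C_\Omega(s/Ld)^{N-1}$ of the points $z_k$. Summation over dyadic shells gives
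\begin{equation}\label{Theta}
\Theta(x):=\sum_j(1+|y_j(x)|)^{-N}\le\frac{Cd}{d+\rho(x)}.
\end{equation}
In particular $\Theta$ is bounded and $\|\Theta\|_{L^{2N}(\Omega)}\to0$ as $d\to0$. In the same way, if $d$ is small, $\rho(x)\le2d$ and $x_j$ is a centre nearest to $x$, then
\begin{equation}\label{sum}
\sum_{k\ne j}|y_k(x)|^{-N}\le C_\Omega L^{-N},\qquad\sum_{k\ne j}a_k|y_k(x)|^{-N}\le C_\Omega L^{-N}a_j.
\end{equation}
For the second inequality, observe that $a_k\le2a_j$ when $|x_k-x_j|$ is less than a number depending only on $u$, while the other terms add up to $O(d)$.

For a family $\mathbf c=(\mathbf c_j)$ of vectors of $\R^{N+1}$, define the harmonic function
$$\Xi[\mathbf c]=\sum_{j}\sum_{i=0}^N\mathbf c_{ji}\,\phi_i(y_j).$$
By Lemma \ref{L4}, \eqref{sum} and the gradient estimate for harmonic functions, the map
\begin{equation}\label{jet}
\mathbf c\mapsto(\mathcal J_j\Xi[\mathbf c])_j
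\end{equation}
differs from the identity by at most $C_\Omega L^{-N}$, for each of the norms $\max_j|\mathbf c_j|$ and $\max_j|\mathbf c_j|/a_j$. For large $L$ its inverse has norm at most $2$ in both cases.

Next we introduce the bubbles
$$U_j=Ka_j\big(\eps_j^2+|y_j|^2\big)^{\frac{2-N}2},\qquad\eps_j=\frac{(Ka_j)^{\frac2{N-2}}}{\sqrt{N(N-2)}}\,d.$$
They solve $-\Delta U_j=U_j^p$ in $\R^N$, and $C^{-1}d\le\eps_j\le Cd$. Put $\Psi_j=U_j+a_j\phi(y_j)$. For $|y_j|\ge\frac12$, the difference $\Psi_j-a_j\Psi(y_j)$ and its gradient in $y_j$ are bounded by $C_\Omega a_j\eps_j^2|y_j|^{-N}$. The approximate solution is
$$W=u+\sum_j\Psi_j+\Xi[\mathbf c],$$
where $\mathbf c$ is determined by the balancing conditions
\begin{equation}\label{bal}
\mathcal J_j(W-U_j)=0\qquad\text{for all }j.
\end{equation}
Since $\mathcal J(1+\phi)=0$, these conditions read
$$\mathcal J_j\Xi[\mathbf c]=-\mathcal J_j(u-a_j)-\sum_{k\ne j}\mathcal J_j\Psi_k.$$
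The uniform continuity of $u$ and the interior gradient estimate show that $\mathcal J_j(u-a_j)\to0$ as $d\to0$, uniformly in $j$. By \eqref{sum}, $|\mathbf c_j|\le C_\Omega L^{-N}a_j$ for small $d$. If $x\in\partial\Omega$ and $x_j$ is a nearest centre, Lemma \ref{L4}-3 and \eqref{sum} then give $W(x)\ge a_j(\frac12-C_\Omega L^{-N})-o(1)$. We now fix $L$, depending only on $\Omega$, so that for small $d$
\begin{equation}\label{pos}
W\ge\tfrac14\min_{\overline\Omega}u\qquad\text{on }\partial\Omega.
\end{equation}

In $\Omega_0$ we have $|W-u|+\sum_jU_j^p\le C\Theta$. In $B^j$ both $W-U_j$ and $-\Delta(W-U_j)=u^p+\sum_{k\ne j}U_k^p$ are bounded by $C$. Thus, as a function of $y_j$, $W-U_j$ is bounded in $C^{1,3/4}(B_{1/4})$. By \eqref{bal},
\begin{equation}\label{core}
|W-U_j|\le C|y_j|^{7/4}\qquad\text{in }B^j.
\end{equation}

\subsection{The linearized equation}

Let $\varpi=(d+|y_j|)^{3/2}$ in $B^j$ and $\varpi=1$ in $\Omega_0$. On $C(\overline\Omega)$ and $L^{2N}(\Omega)$ respectively we use the norms
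$$\|\varphi\|_*=\sup_\Omega\frac{|\varphi|}\varpi,\qquad\|k\|_{**}=\|k\|_{L^{2N}(\Omega_0)}+\max_jd^{3/2}\|k\|_{L^{2N}(B^j)}.$$
The quantity in the maximum is the $L^{2N}$ norm of $d^2k$ in the variable $y_j$. For $s>\frac12$,
\begin{equation}\label{norm}
d^{3/2}\big\|(d+|y_j|)^{-s}\big\|_{L^{2N}(B^j)}\le Cd^{\frac52-s}.
\end{equation}
We first treat a single bubble. Let $V_0(\xi)=N(N+2)(1+|\xi|^2)^{-2}$.

\begin{lem}\label{L5}
There is a linear map $k\mapsto\zeta$, defined on the measurable functions $k$ with $(1+|\xi|)^{5/2}k$ bounded, such that $\zeta$ is continuous, $-\Delta\zeta-V_0\zeta=k$ in $\R^N$, and
$$\sup\,(1+|\xi|)^{-1}|\zeta|\le C\sup\,(1+|\xi|)^{5/2}|k|.$$
\end{lem}

\pf{Proof} The operator $\mathcal K\zeta=(-\Delta)^{-1}(V_0\zeta)$ is compact on the space $C_0(\R^N)$ of continuous functions vanishing at infinity. By iteration its fixed points are $O(|\xi|^{2-N})$ and have finite energy. By the nondegeneracy of the bubble \cite{BiEg}, they are spanned by
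$$\zeta_0=(1-|\xi|^2)(1+|\xi|^2)^{-N/2},\qquad\zeta_i=\xi_i(1+|\xi|^2)^{-N/2}\quad(1\le i\le N).$$
The range of $I-\mathcal K$ is annihilated by the $N+1$ functions $V_0\zeta_i$. By Fredholm's alternative these conditions characterize it.

We have $\int V_0\zeta_0=-\int\Delta\zeta_0\ne0$ and $\int V_0\zeta_i\xi_i>0$ for $i\ge1$. By parity, there is a unique affine function $l$ with $\int(k+V_0l)\zeta_i=0$ for $0\le i\le N$; all these integrals converge absolutely. Then $(-\Delta)^{-1}(k+V_0l)$ belongs to $C_0(\R^N)$ and is annihilated by the $V_0\zeta_i$. It equals $(I-\mathcal K)\tilde\zeta$ for a unique $\tilde\zeta$ in a fixed closed complement of the kernel. We take $\zeta=l+\tilde\zeta$.\qed

Put $Q=pu^{p-1}+p\sum_jU_j^{p-1}\one_{B^j}$. No boundary condition is imposed in the next lemma.

\begin{lem}\label{L6}
For small $d$ there is a linear map $\mathcal S:L^{2N}(\Omega)\to C(\overline\Omega)$ such that $(-\Delta-Q)\mathcal Sk=k$ in $\Omega$ and $\|\mathcal Sk\|_*\le C\|k\|_{**}$.
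\end{lem}

\pf{Proof} {\it Step 1: the operator without bubbles.} Consider
$$-\Delta-pu^{p-1}:W^{2,2N}(\Omega)\to L^{2N}(\Omega).$$
Its range contains that of the Dirichlet problem, hence it is closed and of finite codimension. A function which annihilates it, extended by zero, is a compactly supported solution of $-\Delta\varphi=pu^{p-1}\one_\Omega\varphi$ in $\R^N$. It vanishes by unique continuation. The operator is thus onto, and a finite rank correction of the Dirichlet solution operator gives a bounded right inverse $\mathcal S_0$, independent of $d$.\smallskip

\noindent{\it Step 2: the outer correction.} Let $\|k\|_{**}\le1$. The function $v^{0}=\mathcal S_0(k\one_{\Omega_0})$ is bounded in $C^{1,1/2}(\overline\Omega)$. From the Newtonian potential of $k\one_{B^j}$ we subtract the combination of $\Phi(y_j+3e_N)$ and its first derivatives which has the same terms of orders $2-N$ and $1-N$ at infinity. This gives a function $v_j$ such that, in $\Omega$,
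$$-\Delta v_j=k\one_{B^j},\qquad|v_j|\le C(1+|y_j|)^{-N}.$$
In each variable $y_j$ the sum $v^{0}+\sum_iv_i$ is bounded in $C^{1,1/2}(B_{1/4})$. Inverting \eqref{jet}, we find a bounded family $\mathbf c'$ such that $v=v^{0}+\sum_iv_i+\Xi[\mathbf c']$ satisfies $\mathcal J_jv=0$ for all $j$. Then $|v-v^{0}|\le C\Theta$ in $\Omega$, $|v|\le C|y_j|^{3/2}$ in $B^j$, and
$$-\Delta v=k+pu^{p-1}v^{0}.$$

\noindent{\it Step 3: the inner correction.} In the variable $\xi=y_j/\eps_j$ we have $(d\eps_j)^2pU_j^{p-1}=V_0$ and $|V_0v\one_{B^j}|\le Cd^{3/2}(1+|\xi|)^{-5/2}$. Lemma \ref{L5} provides $w_j$ with
$$-\Delta w_j-pU_j^{p-1}w_j=pU_j^{p-1}v\one_{B^j},\qquad|w_j|\le Cd^{1/2}(d+|y_j|).$$
By interior estimates, $|\nabla_{y_j}w_j|\le Cd^{1/2}$ for $\frac14\le|y_j|\le\frac13$. Let $\chi_j=\chi(y_j)$, where $\chi\in C_c^\infty(B_{1/3})$ equals $1$ in $B_{1/4}$. The function $\varphi=v+\sum_j\chi_jw_j$ depends linearly on $k$ and satisfies $\|\varphi\|_*\le C$. Moreover
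\begin{align*}
k-(-\Delta-Q)\varphi&=pu^{p-1}(\varphi-v^{0})\\
&\quad+\sum_j\Big((1-\chi_j)pU_j^{p-1}v\one_{B^j}+2\nabla\chi_j\cdot\nabla w_j+w_j\Delta\chi_j\Big).
\end{align*}
The right-hand side is bounded by $C\Theta$ in $\Omega_0$ and by $Cd^{-3/2}$ in each $B^j$. Its norm $\|\cdot\|_{**}$ is therefore at most $C(\|\Theta\|_{L^{2N}}+d^{1/2})$, which is less than $\frac12$ for small $d$. A Neumann series yields $\mathcal S$.\qed

\subsection{Proof of Proposition \ref{P2}}

We solve $-\Delta(W+\varphi)=|W+\varphi|^p$ by means of the fixed point problem
\begin{equation}\label{fix}
\varphi=\mathcal S\big(\mathcal E+\mathcal N(\varphi)\big),
\end{equation}
where
$$\mathcal E=|W|^p-u^p-\sum_jU_j^p,\qquad\mathcal N(\varphi)=|W+\varphi|^p-|W|^p-Q\varphi.$$
In $\Omega_0$ we have $|\mathcal E|\le C\Theta$. In $B^j$, $U_j$ is comparable to $(d+|y_j|)^{2-N}$, so \eqref{core} gives $|\mathcal E|\le C(d+|y_j|)^{-9/4}$. By \eqref{norm},
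$$\|\mathcal E\|_{**}\le C\big(\|\Theta\|_{L^{2N}}+d^{1/4}\big)\to0.$$

Let $\|\varphi\|_*\le\eta\le1$. Since $u$ is bounded away from zero, the pointwise derivative of $\mathcal N$ with respect to $\varphi$ is bounded by $C(\Theta+\eta)$ in $\Omega_0$. In $B^j$ we have $|W+\varphi-U_j|\le C$, and this derivative is bounded by
$$C(U_j^{p-2}+1)\le C(d+|y_j|)^{-3}.$$
We apply \eqref{norm} with $s=\frac32$. On the ball $\|\varphi\|_*\le\eta$, the Lipschitz constant of $\mathcal N$ from $\|\cdot\|_*$ to $\|\cdot\|_{**}$ is thus at most $C(\|\Theta\|_{L^{2N}}+\eta+d)$. For $\eta$ and then $d$ small, the contraction principle gives a solution of \eqref{fix} with $\|\varphi\|_*\le C\|\mathcal E\|_{**}\to0$.

The function $u_d=W+\varphi$ is continuous in $\overline\Omega$ and superharmonic, and by \eqref{pos} it is positive on $\partial\Omega$. Hence it is an admissible solution. By \eqref{Theta}, $u_d\to u$ locally uniformly. Where $|y_j|\le\eps_j$ we have $U_j\ge C^{-1}d^{2-N}$, so that $u_d\ge\frac12U_j$ there for small $d$. This shows that $\min_ju_d(x_j)\to\infty$, and also that
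$$\int_{B^j}u_d^p\rho\,dx\ge2^{-p-1}d\int_{\{|y_j|\le\eps_j\}}U_j^p\,dx=c(N)\,a_jd^{N-1}.$$
The balls $B_{Ld}(z_j)$ cover $\partial\Omega$, whence $\int_{\partial\Omega}u\,dS\le C_\Omega(Ld)^{N-1}\sum_ja_j$ for small $d$. Inequality \eqref{mass} follows.\qed

\subsection{Proofs of Theorem \ref{T3} and Corollary \ref{C}}

\pf{Proof of Theorem \ref{T3}} Let $u_0$ be the restriction of a bubble to $\overline\Omega$, and let $d_{-1}>0$ be small. Suppose that the admissible solution $u_k$ and the number $d_{k-1}$ are constructed. Choose $0<\delta_k<d_{k-1}/4$ such that
\begin{equation}\label{lev}
\int_{\{\rho=\delta_k\}}u_k\,dS\le2\int_{\partial\Omega}u_k\,dS.
\end{equation}
Proposition \ref{P2}, applied to $u_k$ with $d=d_k<\delta_k/2$ small enough, gives points $z_j^k$, $x_j^k$ and an admissible solution $u_{k+1}$ such that
$$\Big|\log\frac{u_{k+1}}{u_k}\Big|\le2^{-k-1}\ \text{ in }\{\rho\ge\delta_k\},\qquad u_{k+1}(x_j^k)\ge k\ \text{ for all }j.$$
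The sequence $u_k$ converges locally uniformly to a positive smooth solution $u$, and
\begin{equation}\label{cmp}
e^{-1}u_k\le u\le e\,u_k\qquad\text{in }\{\rho\ge\delta_k\}.
\end{equation}

\noindent{\it Assertion 1.} Since $u$ is positive and superharmonic, $\int_\Omega u^p\rho\,dx<\infty$. The balls used at step $k$ lie in $\{\delta_{k+1}<\rho<\delta_k\}$, and these layers are disjoint. By \eqref{mass} and \eqref{cmp},
$$c_1\sum_k\int_{\partial\Omega}u_k\,dS\le e^p\int_\Omega u^p\rho\,dx<\infty.$$
Then \eqref{lev} and \eqref{cmp} imply $\int_{\{\rho=\delta_k\}}u\,dS\to0$. If $\nu$ is the trace of $u$, we have $\mathbb P_\Omega[\nu]\le u$ and $\int_{\{\rho=\delta_k\}}\mathbb P_\Omega[\nu]\,dS\to\nu(\partial\Omega)$. Hence $\nu=0$.\smallskip

\noindent{\it Assertion 2.} By \eqref{cmp}, $u(x_j^k)\ge k/e$. Moreover $x_j^k\in\Gamma_a(z)$ whenever $|z-z_j^k|<ad_k$. By maximality of $\{z_j^k\}_j$, for every $z\in\partial\Omega$ and every $k$ this inequality holds with $a=L$ for some $j$.\smallskip

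\noindent{\it Assertion 3.} Let $0<a<1$. If \eqref{unb} fails at $z$, then $z$ belongs, for some $n$, to the closed set
$$\Sigma_n=\{z\in\partial\Omega:|z-z_j^k|\ge ad_k\ \text{ for all }k\ge n\text{ and all }j\}.$$
For $k\ge n$, every surface ball of radius $(L+1)d_k$ contains a surface ball of radius $ad_k$ which does not meet $\Sigma_n$. Thus $\Sigma_n$ has no density point, and it is a null set. We conclude by letting $a\to0$ along a sequence.\qed

\pf{Proof of Corollary \ref{C}} 1- If $p>5$, Theorem \ref{T1} applies with $q=p$ and $\theta=p+1$. If $p<\frac{N+2}{N-2}$, every positive solution satisfies $u^{p-1}\le C\rho^{-2}$ by \cite{PQS}. The Harnack inequality for the operator $-\Delta-u^{p-1}$ then gives \eqref{wh}, and the rest of the proof of Theorem \ref{T1} is unchanged.\smallskip

\noindent 2- The case $n=N$ is Theorem \ref{T3}. If $n<N$, write $x=(x',x'')\in\R^n\times\R^{N-n}$, and let $u(x')$ be the solution given by Theorem \ref{T3} in the unit ball of $\R^n$. Choose a bounded smooth domain $\Omega$ with
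$$\{|x'|<1,\ |x''|<1\}\subset\Omega\subset\{|x'|<1\}.$$
Then $u$ solves \eqref{LE} in $\Omega$, and it is nontangentially unbounded at every point of the relatively open subset $\{|x'|=1,\ |x''|<1\}$ of $\partial\Omega$.\qed

\end{document}
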